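\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb}
\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\Vc{\mathcal{V}}
\def\Rc{\mathcal{R}}
\def\eps{\varepsilon}
\def\d{\partial}
\def\wt{\widetilde}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\area}{area}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\title[Boundaries of type B components]{Regluing and the boundaries of type B hyperbolic components}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider a type B hyperbolic component in the curve of quadratic rational functions with a critical point of period $k$.
We prove that all its internal rays land, and that a ray of non-periodic angle has a one-point impression.
The function at that point is obtained from a hyperbolic function by an explicit regluing, and its Julia set is locally connected.
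No restriction is placed on the period, on the component, or on the recurrence of the free critical point.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview and main results}
Let a rational function move inside a hyperbolic component until it reaches the boundary.
The dynamics on the Julia set stays the same all along the way.
What happens to it at the last moment?
For polynomials, external rays help to answer this.
A general rational function has no such rays, and it is not clear in advance that the limit remembers anything of its Julia set.

We consider this question in the curve $\Vc_k$ of conjugacy classes of quadratic rational functions with a marked critical point of exact period $k$.
The other critical point is called free.
A hyperbolic component of $\Vc_k$ is of {\em type B} if the free critical point lies in the immediate basin of the marked cycle, and of {\em type C} if it lies in the rest of the basin \cite{Re1,M1}.

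Timorin \cite{T1} described the functions that lie on the boundary of a type C component and on no type B boundary.
His tool is {\em regluing}.
A regluing of disjoint arcs $\alpha:[-1,1]\to S^2$ into disjoint arcs $\beta:[-1,1]\to S^2$ is a continuous bijection $\Phi$ between the complements of the two families with the following property: as $z$ tends to $\alpha(x)$ from the side $\pm$, the point $\Phi(z)$ tends to $\beta(\pm\sqrt{1-x^2})$.
Thus each arc is slit open and then closed so that its two ends come together.

Type B boundaries were left open in \cite{T1}; the case $k=2$ is treated in \cite{T2}.
Two facts are essential in \cite{T1}: the closed periodic Fatou components move holomorphically across the boundary, and the free critical point is non-recurrent.
On a type B boundary, the first fact fails everywhere and the second fails almost everywhere.

Fix $k\ge 3$ and a type B component $H\subset\Vc_k$.
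It is a disk with one critically finite center.
The B\"ottcher coordinate of the free critical value defines a covering $\zeta$ of the unit disk by $H$, of degree three and branched only at the center (see \cite{Re1,M3} for the structure of $H$).
An {\em internal ray of angle $t$} is a component of $\zeta^{-1}\{re^{2\pi it}\ |\ 0<r<1\}$.
Internal rays correspond to prime ends of $H$.
We take their impressions in the compactification of $\Vc_k$ by finitely many punctures.
An angle is called periodic if it is periodic under doubling.

\begin{theorem}
\label{t_rays}
The impression of every internal ray of $H$ with non-periodic angle is a single point of $\Vc_k$.
Every internal ray with periodic angle lands at a function with a parabolic cycle or at a puncture.
\end{theorem}

The second statement is elementary and is included for completeness.
To describe the landing point in the first statement, take any function $h$ on the ray.
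A gradient line of the potential leads from the free critical value of $h$ down to the Julia set.
Its preimage is an arc through the free critical point.
This arc and its iterated pullbacks will be called {\em cuts}.

\begin{theorem}
\label{t_model}
Let $f$ be the landing point of an internal ray with non-periodic angle, and let $h$ lie on this ray.
Then the cuts of $h$ are disjoint, and $f=\Phi\circ h\circ\Phi^{-1}$, where $\Phi$ is a regluing of the cuts that is holomorphic at all Fatou points outside the cuts.
The Julia set of $f$ is obtained from that of $h$ by identifying the two ends of every cut.
In particular, it is locally connected.
\end{theorem}

By Lindel\"of's theorem, every accessible boundary point of $H$ is the landing point of an internal ray. We obtain the following.

\begin{corollary}
The Riemann map from the unit disk onto $H$ extends continuously to all but countably many points of the circle.
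Every function in $\d H\cap\Vc_k$ that is accessible from $H$ either has a parabolic cycle or is one of the regluings of Theorem \ref{t_model}.
\end{corollary}

We do not prove that the impressions of periodic rays are trivial.
This is the only missing ingredient for the local connectivity of $\d H$.

For families of polynomials, boundaries of components of this kind have been described by means of Yoccoz puzzles, see \cite{Ro,Wa} and, for capture components, \cite{CWY}.
In $\Vc_2$, puzzles can be made of chains of touching Fatou components \cite{T2,AY}.
Such chains are not available for general $k$, since the Julia set may be a Sierpi\'nski carpet.
Invariant graphs are known to persist near geometrically finite functions \cite{Re2}, and geometrically finite boundary points of hyperbolic components were studied in \cite{CT,GYZ}.
Further models by regluing are given in \cite{MT}.
These results do not tell us that an irrational ray of $H$ ends at a function with a puzzle.

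Our main step is an a priori estimate that takes the place of a persistent puzzle.
We construct real functions on the Julia set of $h$ that agree at the two ends of every cut and have small oscillation on average (Section \ref{s_test}).
They extend to the dynamical spheres of all functions near the end of the ray with uniformly bounded Dirichlet integral (Section \ref{s_proof}).
The reason is that the whole integral is carried by the Fatou set, whose conformal structure is known.
The construction is a fixed point argument, and the contraction comes from the combinatorial lemma of Branner--Hubbard and Yoccoz.
Discrete energies of this kind go back to Cannon \cite{Ca}, and the treatment of the cuts is in the spirit of Schramm's transboundary extremal length \cite{Sc}.

\section{The topological model}

{\footnotesize
We define the quotient dynamical system that appears in Theorem \ref{t_model} and show that it expands continua.
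}

\subsection{Rays and cuts}
Let $F\in H$ be different from the center.
Normalize $F$ so that the marked critical point is $\infty$, the free critical point is $0$, and $F^{k-1}(\infty)=1$.
Then $F(-z)=F(z)$.
For $i\in\Z/k$, let $\Omega_i$ be the Fatou component containing $F^i(\infty)$.
We have $0\in\Omega_j$ for some $j\ne 0$.
The Julia set $J_F$ is connected and locally connected, and all Fatou components are Jordan domains \cite{Pi}.

There are B\"ottcher coordinates $w_i$ at the points $F^i(\infty)$ such that $w_1\circ F=w_0^2$ and $w_{i+1}\circ F=w_i$ for $i\ne 0$.
We have $\zeta(F)=w_{j+1}(F(0))$, and every $w_i^{-1}$ is univalent on the disk of radius $|\zeta(F)|$.
The {\em potential} $G$ is defined on the Fatou set by $G=-\log|w_0|$ near $\infty$ and $G\circ F=2^{1/k}G$.
Its {\em poles} are the iterated preimages of $\infty$, and its critical points are the iterated preimages of $0$.

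A {\em trajectory} is a descending gradient line of $G$.
A {\em ray} is a trajectory starting at a pole; it has an angle, read in the B\"ottcher coordinates.
A trajectory either {\em crashes} into a critical point of $G$ or lands on $J_F$.
By hyperbolicity, trajectories that start near $J_F$ are short, locally uniformly in $F$.
Hence the landing point of a trajectory that does not crash depends continuously on the initial data and on $F$.

Suppose that the angle $s=\arg\zeta(F)/2\pi$ is not periodic.
The point $F(0)$ lies on the ray of angle $s$ from $F^{j+1}(\infty)$.
This ray does not crash, since otherwise one of its images would pass through $F(0)$ again.
Let $y_1$ be its landing point, and set $y_n=F^{n-1}(y_1)$.
The preimage of the part of the ray between $F(0)$ and $y_1$ is a crosscut $\alpha$ of $\Omega_j$, with ends $y$ and $y'=-y$.
Let $A\subset\d\Omega_j$ be the closed arc that $\alpha$ cuts off from $F^j(\infty)$.

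All points $F^n(0)$, $n\ge 1$, lie on rays that start at the cycle and do not crash.
So the closed region between $\alpha$ and $A$ contains no post-critical points, and it lifts homeomorphically under all iterates of $F$.
A {\em cut of generation $m$} is a lift of $\alpha$ under $F^m$.
The pair of its ends is a {\em leaf of generation $m$}.
Equivalently, a leaf is the pair of ends of a lift of $A$.
The diameters of these lifts tend to zero as $m\to\infty$.

\begin{lemma}
\label{l_angle}
Let $\Omega$ be a Fatou component.
For every pole $p\in\Omega$, there is a continuous monotone map $r_p:\d\Omega\to\R/\Z$ that takes the landing point of a ray from $p$ to its angle.
Its nontrivial fibers are arcs cut off from $p$ by cuts.
If two different points of $\d\Omega$ have the same image under all maps $r_p$, then they form a leaf.
The point $y_1$ is not periodic, and the cuts are disjoint.
\end{lemma}

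\begin{proof}
The landing points of the rays from $p$ depend monotonically on the angle.
They jump only at rays that crash, and the one-sided limits are then the ends of a cut.
If two rays landed together, so would an interval of rays.
An iterate of $F$ maps this interval onto all angles at $F^j(\infty)$.
But rays from this pole land both near $y$ and near $y'$.
Thus the landing map has a continuous inverse $r_p$ as claimed.

Suppose that no $r_p$ distinguishes $z$ from $z'$.
Start with any pole.
Then $z$ and $z'$ lie behind a cut into which one of its rays crashes.
Pass to the pole whose ray crashes into this cut from the other side, and repeat.
Either we meet the leaf $\{z,z'\}$, or $z$ and $z'$ lie behind infinitely many nested cuts, in which case $z=z'$.

If $y_1$ were periodic, then its angle $s$ would be periodic.
If two cuts had a common point, then an iterated image of $\alpha$ would meet $\alpha$, and either $s$ or $y_1$ would be periodic.
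\end{proof}

Different periodic components may touch, even along a Cantor set.
The next lemma shows that the recurrence of $y$ does not see these contacts.

\begin{lemma}
\label{l_return}
The points $y_n$ with $n$ not divisible by $k$ stay at a positive distance from $\{y,y'\}$.
\end{lemma}

\begin{proof}
Let $L_i\subset\d\Omega_i$ be the closure of the set of landing points of rays from $F^i(\infty)$.
Then $F(L_i)\subset L_{i+1}$, and $y,y'\in L_j$.
Suppose that $p\in\{y,y'\}$ is in the closure of $\{y_n\ |\ n\equiv i\}$, where $i\not\equiv 0$ modulo $k$.
The orbit of $y_1=F(p)$ is infinite, since otherwise $y_1$ would be periodic.
If $p\in L_m$, then $y_n\in L_{m+n}$ for all $n$, hence $p\in L_{m+i}$.
So $p$ and all $y_n$ with $n\equiv i$ lie in each of the sets $L_j$, $L_{j+i}$, $L_{j+2i}$.
Three disjoint Jordan domains have at most two common boundary points.
Therefore, $i\equiv k/2$.

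It follows that the orbit of $y_1$ contains a sequence $z_r\in L_0\cap L_{k/2}$ with $z_{r+1}=F^{k/2}(z_r)$.
No two of its points form a leaf, because the orbit is infinite.
The map $F^{k/2}:L_{k/2}\to L_0$ preserves angles.
On the other hand, $\d\Omega_0$ and $\d\Omega_{k/2}$ induce opposite cyclic orders on their intersection.
Hence the map $z_r\mapsto z_{r+1}$ reverses the cyclic order on $\d\Omega_0$.
Extend it to a monotone relation of degree $-1$ on this circle, and cut the circle at a fixed point of the relation.
We see that the sequences $z_{2r}$ and $z_{2r+1}$ are eventually monotone, so they converge.
Then the orbit of $y_1$ accumulates only on a cycle.
Thus $p$ and $y_1$ are periodic, a contradiction.
\end{proof}

\subsection{Notation needed for the proofs}
Fix an internal ray $\Rc$ of non-periodic angle $t$ and a function $h\in\Rc$.
Set $J=J_h$.
From now on, $y$, $y'$, $y_n$ and the word ``leaf'' refer to $h$.

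Let $\Sigma\subset H$ be the sector around $\Rc$ given by $|s-t|<1/4$.
For $F\in\Sigma$, the holomorphic motion gives a conjugacy $\iota_F:J\to J_F$.
We write $F\to\Rc_\infty$ if $F\in\Sigma$ has a non-periodic angle and $\zeta(F)\to e^{2\pi it}$.
By density, every point of the impression of $\Rc$ is a limit of this kind.

The preimages under $\iota_F$ of the leaves of $F$ are called {\em $s$-leaves}.
They depend only on the angle $s$ of $F$.
Indeed, functions on one internal ray are related by a continuous family of stretching conjugacies, and these preserve trajectories.
Moving along $|\zeta|=|\zeta(h)|$, we see that the $s$-leaf of generation $0$ tends to $\{y,y'\}$ as $s\to t$.
All other $s$-leaves are obtained by lifting an arc in $J$ close to $A$, and $h$ is expanding on $J$.
Thus {\em the $s$-leaves converge to the leaves as $s\to t$, uniformly over all generations}.

Let $X$ be the quotient of $J$ obtained by collapsing every leaf to a point.
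This is a locally connected metrizable continuum; fix a metric on it.
For $O\subset X$, we write $\wt O$ for its preimage in $J$.
The function $h$ induces an open map $g:X\to X$.
It is a local homeomorphism except at the point $c=\{y,y'\}$.
A neighborhood of $c$ consists of two copies of a neighborhood of $g(c)$, glued at $c$.
The point $c$ is not periodic.

\subsection{Expansion of continua}

\begin{proposition}
\label{p_exp}
There is $\eps>0$ such that every continuum $Y\subset X$ with $\diam g^n(Y)\le\eps$ for all $n\ge 0$ is a point.
\end{proposition}

\begin{proof}
Fix a small $\delta>0$, and then a much smaller $\eps$.
The preimage in $J$ of a set of diameter $\le\eps$ lies either in a disk of radius $\delta$ or very near a leaf of bounded generation.
In the second case, a bounded number of iterations takes it into a disk of radius $\delta$ around $y_1$.
So there are infinitely many $n$ such that $h^n(\wt Y)$ lies in a disk $D$ of radius $\delta$.

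Suppose that $Y$ is not a point, and take such $n$ large.
The lifts of $D$ under $h^n$ divide $\wt Y$ into at least two very small closed parts.
A leaf contained in $D$ bounds a short lift of $A$.
Hence a leaf of generation $\ge n$ in $\wt Y$ has both ends in the same part.
Since $Y$ is connected, the parts are linked together by leaves of generation $<n$.

Consider two different leaves of generations $m_1\le m_2<n$ that have ends in the same part.
Applying $h^{m_2}$, we see that $m_1<m_2$ and that $y_{m_2-m_1}$ is within $O(\delta)$ of $y$ or $y'$.
By Lemma \ref{l_return}, the number $m_2-m_1$ is divisible by $k$.
Thus $h^{m_2}$ maps the Fatou components containing the two cuts onto $\Omega_j$.
The images of the two ends can be joined by a short arc in the Jordan domain $\Omega_j$.
Lifting this arc, we see that the two components coincide.

Let $n\to\infty$.
We conclude that all leaves in $\wt Y$ come from cuts in one component $\Omega$, and that they are dense in $\wt Y$.
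So $\wt Y\subset\d\Omega$, and the maps $r_p$, $p\in\Omega$, descend to $Y$.
By Lemma \ref{l_angle}, one of the sets $r_p(Y)$ is a non-degenerate arc.
Then $\wt Y$ contains the landing points of an interval of rays, and some image of $\wt Y$ contains $L_0$.
This is impossible for small $\eps$.
\end{proof}

\section{Pullbacks}
\label{s_pull}

{\footnotesize
We derive from Proposition \ref{p_exp} the existence of a puzzle in the model, and state the combinatorial lemma of Branner--Hubbard and Yoccoz in the form that we need.
}

\subsection{Shrinking and nice sets}
A {\em pullback of order $n$} of a connected open set $O\subset X$ is a component of $g^{-n}(O)$.

\begin{lemma}
\label{l_shrink}
There is $\delta_0>0$ with the following property.
For $\diam O\le\delta_0$, the diameters of the pullbacks of $O$ of order $n$ tend to zero as $n\to\infty$, uniformly in $O$.
They also tend to zero as $\diam O\to 0$, uniformly in $n$.
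\end{lemma}

\begin{proof}
Let $\eps'\le\eps$.
Suppose that arbitrarily small sets have pullbacks of diameter $>\eps'$.
In the closure of such a pullback, of order $n$, choose a continuum $Y$ with $\max_{i\le n}\diam g^i(Y)=\eps'$.
If the maximum is attained at $i$, then $n-i\to\infty$, because $g$ is finite-to-one.
A Hausdorff limit of the continua $g^i(Y)$ contradicts Proposition \ref{p_exp}.
This proves the second statement.
If all pullbacks have diameter $\le\eps$, then every Hausdorff limit of pullbacks of growing orders is a point, by the same proposition.
\end{proof}

Call a connected open set {\em small} if its diameter is at most $\delta_0$.
We decrease $\delta_0$ so that $g$ has degree 1 on every pullback of positive order of a small set that avoids $c$, and degree 2 on those that contain $c$.
The {\em degree} of a pullback $P$ of $O$ of order $n$ is the degree of $h^n:\wt P\to\wt O$.

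A small neighborhood $V$ of $c$ is {\em nice} if every pullback of $V$ that meets $V$ lies in $V$.
Any two pullbacks of a nice set are nested or disjoint.
The construction in the next proof is due to Rivera-Letelier \cite{RL}.

\begin{lemma}
\label{l_nice}
There are arbitrarily small nice sets $V$ such that every pullback of $V$ of positive order that contains $c$ is compactly contained in $V$.
\end{lemma}

\begin{proof}
Choose $N$ such that pullbacks of small sets of orders $\ge N$ have diameter $<\delta_0/8$.
Take a large $n$.
Let $O'\subset O$ be the components containing $g^n(c)$ of the balls of radii $\delta_0/8$ and $\delta_0/2$ around this point.
Let $B'\subset B$ be their pullbacks of order $n$ containing $c$.

Suppose that a pullback $B_m$ of $B$ of order $m\ge 1$ meets $B$.
Since $B$ is tiny and $c$ is not periodic, we have $m\ge N$.
The set $g^n(B_m)$ is a pullback of $O$ of order $m$, so its diameter is $<\delta_0/8$.
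Therefore, $B_m\subset B$ if $B_m$ meets $B'$, and $B_m\Subset B'$ if $B_m\ni c$.

Let $V^M$ be the component of $\bigcup_{m=0}^M g^{-m}(B')$ containing $c$.
We show by induction that $V^M\subset B$.
Consider a component $Y$ of $\bigcup_{m=1}^M g^{-m}(B')$ that meets $B'$, and the least $m\ge 1$ such that $Y$ meets $g^{-m}(B')$.
Then $g^m(Y)\subset V^{M-m}\subset B$.
So $Y$ lies in a pullback of $B$ that meets $B'$, hence in $B$.
The set $V=\bigcup_M V^M$ has the required properties.
\end{proof}

\subsection{Divergent nests}

\begin{proposition}
\label{p_nest}
For every $x\in X$, there are small sets $O'\Subset O$ and pullbacks $P_1\supset P_2\supset\dots$ of $O$ containing $x$, of orders $0<\ell_1<\ell_2<\dots$ and degrees $d_i$, such that
$$
g^{\ell_i}(P_{i+1})\subset O',\qquad \sum_i\frac 1{d_i}=\infty.
$$
\end{proposition}

\begin{proof}
Suppose first that $c$ is not recurrent, or that the orbit of $x$ does not accumulate on $c$.
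By Lemma \ref{l_shrink}, the pullbacks of sufficiently small sets along the orbit of $x$ then have bounded degrees.
Take $O'\Subset O$ around a limit point of this orbit, and use a sparse sequence of visits to $O'$.

Now suppose that $c$ is recurrent and that the orbit of $x$ accumulates on $c$.
Take $V$ from Lemma \ref{l_nice}, and let $R$ be the first return map to $V$.
Let $V_n$ be the component of the domain of $R^n$ containing $c$.
The map $R$ has degree 2 on $V_1$ and degree 1 on all other components of its domain.
Hence the tableau of $c$ obeys the usual rules.
It is recurrent, and it is not periodic, since the sets $V_n$ shrink to the non-periodic point $c$.
The lemma of Branner--Hubbard and Yoccoz \cite{BH,M2}, whose proof uses only the tableau rules, says that
$$
\sum\frac 1{\deg(R^n|V_n)}=\infty,
$$
where the sum is over all $n$ such that $R^n(V_{n+1})=V_1$.

For each such $n$, pull $V_n$ back along the orbit of $x$ up to its first entry into $V_{n+1}$.
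This pullback has degree 1 over $V_n$.
Indeed, an intermediate pullback containing $c$ would lie in $V_{n+1}$ and would give an earlier entry.
These sets form the required nest, with $O=V$ and $O'=V_1$.
\end{proof}

\section{The proof of Theorems \ref{t_rays} and \ref{t_model}}
\label{s_proof}

{\footnotesize
We introduce test functions and use them to control the Julia sets as $F\to\Rc_\infty$.
The existence of test functions is proved in Section \ref{s_test}.
}

\subsection{Test functions}
Cover $J$ by finitely many disks whose radius is much smaller than $|y-y'|$ and than the distance from $J$ to the post-critical set of $h$.
A {\em tile of level $n$} is a lift of one of these disks under $h^n$.
By the Koebe theorem, tiles have bounded shape.
Since the area of the set of points that stay near $J$ for $n$ steps decays exponentially, there is $\theta<1$ such that
\begin{equation}
\label{e_area}
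\sum_{\text{tiles $\tau$ of level }n}(\diam\tau)^2\le C\theta^n.
\end{equation}
For a real function $\psi$ on $J$, set
$$
e_n(\psi)=\sum_{\text{tiles $\tau$ of level }n}\osc(\psi,\tau\cap J)^2.
$$
Let $I$ be any arc in the boundary of a Fatou component $\pm\Omega_i$.
It splits into a bounded number of arcs, each lying in a tile of level $0$.
Hence
\begin{equation}
\label{e_arc}
\sum_{\text{lifts $I'$ of $I$ under }h^n}\osc(\psi,I')^2\le Ce_n(\psi).
\end{equation}

We say that $\psi$ is {\em matched} on a pair of points if it takes the same value at both.
A {\em test function} is a continuous function $\psi$ on $J$ such that $e_n(\psi)$ decays exponentially, and such that $\psi$ is matched on all $s$-leaves for all non-periodic $s$ in a neighborhood of $t$.

\begin{theorem}
\label{t_test}
For any open sets $O'\Subset O\subset X$, there is a test function $\psi:J\to[0,1]$ that equals $1$ on $\wt O'$ and has compact support in $\wt O$.
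\end{theorem}

\subsection{Extension to the sphere}
Let $F\in\Sigma$ have a non-periodic angle $s$, with $\zeta(F)$ close to $e^{2\pi it}$.
The {\em shadow} of a point $z\in\overline\C$ other than a pole is the following subset of $J$.
If $z\in J_F$, it is $\iota_F^{-1}(z)$.
Otherwise, follow the trajectory from $z$ to its landing point or, if it crashes, to both ends of the cut that it meets, and apply $\iota_F^{-1}$.
If $\psi$ is continuous and matched on $s$-leaves, let $\psi^\flat(z)$ be its value on the shadow of $z$.
The function $\psi^\flat$ is continuous on the complement of the poles.

We need a partition of unity on the Fatou set.
Let $\sigma$ be a smooth nondecreasing function of $G$ on small disks around the points of the cycle.
We take it equal to $1$ near the cycle and to $0$ for $G\le G_0$, where $G_0$ is a large constant, and extend it by zero.
The {\em depth} of a point is the time it takes to enter the support of $\sigma$; on $J_F$ it is infinite.
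The function $\rho=\sigma\circ F-\sigma$ is nonnegative, and
$$
\sigma+\sum_{n\ge 0}\rho\circ F^n=1
$$
on the Fatou set.
Split $\rho$ into finitely many smooth nonnegative summands, each supported in a {\em cell}.
A cell is either a polar rectangle near a point of the cycle, or a disk around a non-periodic pole $-F^i(\infty)$.
All these choices are made once and for all in the B\"ottcher coordinates.

A {\em piece of level $n$} is a component $W$ of the preimage of a cell under $F^n$.
It carries the pullback $\rho_W$ of the corresponding summand.
Every orbit visits the cells a bounded number of times, within a bounded time interval.
Therefore, the pieces have bounded overlap, the depth of a point of $W$ is $n+O(1)$, and the degree of $F^n$ on $W$ is bounded.
In particular, $\int|\nabla\rho_W|^2\le C$.
Here and below, the constants do not depend on $F$.

\begin{lemma}
\label{l_osc}
If $\psi$ is continuous and matched on $s$-leaves, then
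$$
\sum_{W\text{ of level }n}\osc(\psi^\flat,W)^2\le C(n+1)^2e_n(\psi).
$$
\end{lemma}

\begin{proof}
Fix a cell, and let $p$ be its pole.
Cut the cell along two arbitrary rays from $p$ and along all rays from $p$ that meet $\{0,F(0),\dots,F^n(0)\}$.
We obtain at most $n+3$ parts.
Each part lies in a Jordan domain bounded by two rays and by an arc $I$ in the boundary of the Fatou component; a ray that crashes is continued along the adjacent half of the cut.
This domain contains no critical values of $F^n$.
So on each lift of our part, $\psi^\flat$ takes only values that $\psi$ takes on the corresponding lift of $\iota_F^{-1}(I)$.

A piece of level $n$ is connected and consists of at most $C(n+1)$ lifted parts.
Hence its oscillation is at most the sum of theirs.
It remains to apply the Cauchy--Schwarz inequality, and to use (\ref{e_arc}) for each of the arcs $I$.
\end{proof}

\begin{proposition}
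\label{p_ext}
Let $O'\Subset O$ be small sets.
There are constants $C$ and $N$ with the following property.
Let $P$ be a pullback of $O$ of order $\ell\ge 0$ and degree $d$.
As $F\to\Rc_\infty$, there eventually exists a continuous function $u_P:\overline\C\to[0,1]$ of class $W^{1,2}$ such that:
\begin{enumerate}
\item $\int|\nabla u_P|^2\le Cd$;
\item if $u_P(z)>0$, then $z$ has depth $>\ell$, and its shadow lies in $\wt P$;
\item if $z$ has depth $\ge\ell+N$, and its shadow lies in $\wt P\cap h^{-\ell}(\wt O')$, then $u_P(z)=1$;
\item the map $F^\ell:\{u_P>0\}\to\{u_O>0\}$ is proper of degree $d$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $\psi$ from Theorem \ref{t_test}.
By Lemma \ref{l_osc}, the sum of $\osc(\psi^\flat,W)^2$ over all pieces is bounded, and there is $n_0>1$ such that $\osc(\psi^\flat,W)<1/3$ on all levels $\ge n_0$.
We may assume that pieces of these levels contain no points of depth $0$.
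Choose a value $b_W$ of $\psi^\flat$ on every piece, and set
$$
v=\sum_{W\text{ of level}\ \ge n_0}b_W\rho_W
$$
on the Fatou set, and $v=\psi^\flat$ on $J_F$.
This function is continuous on the sphere, and $v\le\psi^\flat+1/3$.

There is $N$ such that, at Fatou points of depth $\ge N$, the functions $\rho_W$ in this sum add up to $1$.
At such points, $v\ge\psi^\flat-1/3$ and
$$
\nabla v(z)=\sum(b_W-\psi^\flat(z))\nabla\rho_W(z).
$$
The points of smaller depth meet a bounded number of pieces.
Hence the Dirichlet integral of $v$ over the Fatou set is bounded independently of $F$.

Let us check that $v\in W^{1,2}$.
For fixed $F$, hyperbolicity shows that the sum of $(\diam\iota_F(\tau\cap J))^2$ over the tiles of a given level is bounded.
By the Cauchy--Schwarz inequality,
$$
\sum_{\tau\text{ of level }n}\osc(\psi,\tau\cap J)\,\diam\iota_F(\tau\cap J)\to 0.
$$
It follows that $v(J_F\cap L)$ has length zero for almost every horizontal and almost every vertical line $L$.
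So $v$ is absolutely continuous on almost all of these lines.
Since $J_F$ has zero area, it contributes nothing to the integral.

The function $u_O=\max(0,\min(1,3v-1))$ now has properties (1)--(3) for $\ell=0$.
Moreover, $\psi^\flat>0$ wherever $u_O>0$.

For general $P$, write $\psi\circ h^\ell=\psi_1+\psi_2$, where $\psi_1$ is supported in $\wt P$ and $\psi_2$ vanishes there.
The two supports have disjoint compact images in $X$.
The $s$-leaves have uniformly small images in $X$ for $s$ near $t$.
Thus $\psi_1$ and $\psi_2$ are both matched on $s$-leaves.
On the set $\{u_O\circ F^\ell>0\}$, exactly one of the continuous functions $\psi_1^\flat$, $\psi_2^\flat$ is positive at each point.
Since the poles form a countable set, the same one is positive throughout each component.
Define $u_P=u_O\circ F^\ell$ on the components where $\psi_1^\flat>0$, and $u_P=0$ elsewhere.

The preimages of a generic point under $F^\ell$ correspond bijectively to the preimages of its shadow under $h^\ell$.
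This gives (4).
Properties (1)--(3) follow from those of $u_O$.
\end{proof}

\subsection{Compactness}

\begin{proposition}
The impression of $\Rc$ contains no puncture.
\end{proposition}

\begin{proof}
Let $z\in J$ be a fixed point of $h$.
It does not belong to a leaf.
Choose small neighborhoods $O'\Subset O$ of its image in $X$, all of whose pullbacks along this fixed point have degree 1.
Let $P\subset O'$ be such a pullback, of order $\ell\ge N$.

Let $D$ and $D'$ be the components of $\{u_O>0\}$ and $\{u_P>0\}$ containing $\iota_F(z)$.
Then $F^\ell:D'\to D$ is a conformal isomorphism, and $u_O=1$ on $D'$.
By the Gr\"otzsch inequality, the inner radii of $D$ and $D'$ at $\iota_F(z)$ differ by a factor of at least $e^{2\pi/C}$.
So the multipliers $\mu_1,\mu_2,\mu_3$ of the fixed points of $F$ satisfy $|\mu_i|\ge 1+\eps_1$, for some $\eps_1>0$ independent of $F$.

It follows that ${\rm Re}\,(1-\mu_i)^{-1}\le 1/2-\eps_2$ with $\eps_2>0$.
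The three numbers $(1-\mu_i)^{-1}$ add up to $1$.
Hence each has real part at least $2\eps_2$, and the multipliers are bounded.
Therefore, $F$ stays in a compact part of the moduli space \cite{M1}.
The period of a super-attracting cycle cannot drop in the limit.
\end{proof}

\subsection{The limit is a regluing}
Let $f$ be any function in the impression of $\Rc$, and take a sequence $F\to\Rc_\infty$ converging to $f$.
Since $f$ is not hyperbolic, its free critical point is not in the basin of $\infty$, and our normalization passes to the limit.

We use two standard facts about a continuous function that equals $0$ on one continuum and $1$ on another.
If its Dirichlet integral is small, then one of the continua is small.
If the integral is bounded and neither continuum is small, then the continua are a definite distance apart.

\begin{proposition}
\label{p_conj}
A subsequence of the maps $\iota_F$ converges uniformly to a map $\iota$ that induces a homeomorphism $X\to J_f$ conjugating $g$ to $f$.
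\end{proposition}

\begin{proof}
Take $x\in X$ and the nest $P_i$ of Proposition \ref{p_nest}.
Keep only the indices in one residue class modulo $N$, chosen so that $\sum 1/d_i$ still diverges.
By properties (2) and (3), each $u_{P_i}$ then equals $1$ wherever a later one is positive.
So their gradients have disjoint supports, up to sets of measure zero.
Set
$$
u=\frac 1\Lambda\sum_{i\le m}\frac{u_{P_i}}{d_i},\qquad\Lambda=\sum_{i\le m}\frac 1{d_i}.
$$
Then $\int|\nabla u|^2\le C/\Lambda$, which is as small as we like.
Also, $u$ vanishes on a fixed disk around $\infty$.
We obtain the following statement.
\begin{quote}
$(*)$ For every $\eps>0$, there are a neighborhood $P$ of $x$ and a number $n$ such that, eventually along our sequence, every connected set of points of depth $\ge n$ with shadows in $\wt P$ has diameter $<\eps$.
\end{quote}

Since $J$ is locally connected, $(*)$ implies that the maps $\iota_F$ are equicontinuous.
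Let $\iota$ be a limit; then $\iota\circ h=f\circ\iota$.
As $|\zeta(F)|\to 1$, the depth of every cut of $F$ tends to infinity.
By $(*)$, the diameter of each cut tends to zero.
So $\iota$ descends to $X$, and $\iota(c)=0$.

The set $\iota(J)$ is the limit of the Julia sets $J_F$, so it contains $J_f$.
Every nonempty open subset of $J$ is mapped onto $J$ by an iterate of $h$.
Hence $\iota$ is not constant on any such subset, and $\iota(J)$ contains no Fatou points.

Finally, let $z,z'\in J$ have different images in $X$.
Choose $O'\Subset O$ around the first image, with the second image outside $\overline O$.
The function $u_O$ has bounded Dirichlet integral.
It equals $1$ and $0$ on the $\iota_F$-images of fixed connected neighborhoods of $z$ and $z'$, respectively.
These images do not shrink to points.
Thus they stay apart, and $\iota(z)\ne\iota(z')$.
\end{proof}

In particular, $J_f$ is connected and locally connected, and it contains $0$.
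A Siegel disk would have small boundary arcs with small images, contrary to Proposition \ref{p_exp}.
So the Fatou set of $f$ is the basin of the marked cycle.
Every Fatou component of $f$ contains one pole, and its B\"ottcher parameterization extends continuously to the closed disk.
The diameters of these components tend to zero.

We can now define $\Phi$.
Poles of $h$ continue over $\Sigma$ and converge to poles of $f$; this gives a bijection.
Every Fatou point of $h$ outside the cuts lies on a ray, or is a pole.
Let $\Phi$ take it to the point with the same pole, angle and potential for $f$.
On $J$, outside the leaves, set $\Phi=\iota$.
By $(*)$, the tails of the rays of $F$ are uniformly short.
Hence, if a ray of $h$ lands at $z$, then the corresponding ray of $f$ lands at $\iota(z)$.

Exactly two rays of $h$ crash into a given cut, one from each side.
By continuity, the two corresponding rays of $f$ land at the image of the leaf.
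Their final segments, below the potential of the crash, form an arc $\beta$.
The map $\Phi$ is a bijection between the complement of the cuts and the complement of these disjoint arcs.
It is holomorphic at Fatou points, and it folds each side of a cut onto one half of $\beta$.

It remains to see that $\Phi(z_n)\to\iota(z)$ when Fatou points $z_n$ tend to $z\in J$.
If the $z_n$ belong to one pole, this follows from the continuity of the B\"ottcher parameterization of $f$.
If they belong to different poles, then the diameters of the unions of rays from these poles tend to zero, both for $h$ and for $f$.
Thus $\Phi$ is a regluing, and the conclusion of Theorem \ref{t_model} holds for every $f$ in the impression.

\subsection{Rigidity}
Let $f$ and $f'$ be two functions in the impression, with regluings $\Phi$ and $\Phi'$.
Then $\Phi'\circ\Phi^{-1}$ extends to a homeomorphism $\Psi$ of the sphere that conjugates $f$ to $f'$ and is conformal on the Fatou set.
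The following proposition shows that $f=f'$.
Its proof combines ideas of \cite{HK,Ha,Ka}.

\begin{proposition}
The map $\Psi$ is a M\"obius transformation.
\end{proposition}

\begin{proof}
The arguments of Section \ref{s_pull} apply to $f$ and to planar domains that meet $J_f$.
Indeed, a continuum whose images all stay near $J_f$ lies in $J_f$, so Proposition \ref{p_exp} applies to it.
In Lemma \ref{l_nice}, we fill in the holes of $V$.
It remains nice, because no pullback of $V$ is large enough to surround it.

Call $x\in J_f$ {\em conical} if, for some $\delta>0$ and infinitely many $n$, the disk of radius $\delta$ around $f^n(x)$ pulls back to $x$ with bounded degree.
Call a compact set {\em negligible} if it has absolute area zero.
Such a set has zero area, and its removal does not change extremal distances \cite{AB}.
The property is local.
So, by Baire's theorem, a compact set covered by countably many negligible sets is negligible.

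{\em Step 1: the non-conical points are covered by countably many negligible sets.}
As in Proposition \ref{p_nest}, a point $x$ is conical unless $0$ is recurrent and the orbit of $x$ accumulates on $0$.
Assume that $0$ is recurrent, and consider the disks $V_1\Subset V$.
Recall that $V$ pulls back univalently along any first entry into $V_1$.
The domains of the first return map to $V_1$ are compactly contained in $V_1$.

Suppose that the critical orbit meets infinitely many of these domains.
Then it meets univalent pullbacks of $V$ of arbitrarily high order.
Follow the orbit of $f(0)$ until it first enters such a pullback, then on to $V$, and then to its next visit to $V_1$.
The disk $V$ pulls back univalently along each of the three stretches.
So there are infinitely many $n$ with $R^n(V_{n+1})=V_1$ and $\deg(R^n|V_n)=2$.
Taking first entries into $V_{n+1}$, we see that all points are conical.

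Suppose that the critical orbit meets only finitely many return domains.
Let $Z$ be the compact set of points that stay in them forever under the return map.
Choose a thin annulus in $V_1$ that surrounds all these domains.
Its pullbacks under the restricted return map are disjoint unbranched covers.
By the proof of Proposition \ref{p_nest}, their moduli have infinite sum around every point of $Z$.
Hence $Z$ is negligible \cite[Theorem 2.16]{Mc}, and so are its iterated preimages.
An orbit that converges to the post-critical set eventually enters $Z$.
Any other point of $J_f$ is conical.

{\em Step 2.}
The same holds for $f'$.
A conical point is not a density point of the Julia set, so $J_f$ and $J_{f'}$ have zero area.
By the Koebe theorem for maps of bounded degree (see \cite{Ha}), for every conical point $x$ there are an integer $M=M(x)$ and arbitrarily small disks $B$ centered at $x$ such that
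$$
(\diam\Psi(B))^2\le M\area\Psi(B).
$$
Fix $\eps>0$.
For the points with a given $M$, choose such disks of radii $r_B<\eps$, with images in a neighborhood of $J_{f'}$ of area $\eps 2^{-M}$.
By the Besicovitch theorem, a subfamily of bounded overlap covers all conical points.
For this subfamily, $\sum(\diam\Psi(B))^2\le C\eps$.
The uncovered part $E$ of $J_f$ is compact, hence negligible.

Let $Q$ be a rectangle of width $a$ and height $b$ in the plane of $f'$.
On $\Psi^{-1}(Q)$, consider the metric
$$
|\Psi'|\,{\bf 1}_{\C-J_f}+\sum_B\frac{\diam\Psi(B)}{r_B}\,{\bf 1}_{2B}.
$$
For small $\eps$, every curve that avoids $E$ and joins the preimages of the sides of length $b$ has length at least $a$.
By the maximal inequality, the second summand has $L^2$-norm $O(\sqrt\eps)$.
Since $E$ is negligible, the family of all curves joining these sides in $\Psi^{-1}(Q)$ has modulus at most $b/a$.
This holds for all rectangles, so $\Psi^{-1}$ is quasiconformal \cite{GV}.
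It is conformal almost everywhere, hence M\"obius.
\end{proof}

\subsection{Periodic rays}
Finally, let $t$ have period $q$, and let $f\in\Vc_k$ be a limit point of an internal ray of angle $t$.
The dynamical ray of angle $t$ from $f^{j+1}(\infty)$ lands at a repelling or parabolic periodic point.
In the repelling case, the same ray would land without crashing for all nearby functions.
But it crashes for every function on our internal ray.
So $f^{kq}$ has a fixed point of multiplier $1$.
This algebraic condition fails on $H$, and therefore holds at only finitely many points of $\overline H$.
The limit set of the internal ray is connected, so it is a single point or a single puncture.

This finishes the proof of Theorems \ref{t_rays} and \ref{t_model}, apart from Theorem \ref{t_test}.

\section{Existence of test functions}
\label{s_test}

{\footnotesize
We prove Theorem \ref{t_test}.
We first make a function constant near each end of each leaf, and then remove its jumps across the leaves.
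}

\subsection{Flattening}

\begin{lemma}
\label{l_flat}
Let $\psi_0:\overline\C\to[0,1]$ be Lipschitz.
For every sufficiently small $\eta>0$, there is a continuous map $\Theta:\overline\C\to\overline\C$, moving points by $O(\eta)$, with the following properties.
The function $\psi=\psi_0\circ\Theta$ is constant on the disks $D(y,\eta)$, $D(y',\eta)$ and on each of their iterated lifts under $h$.
The numbers $e_n(\psi)$ decay exponentially.
\end{lemma}

\begin{proof}
Let $\pi_0$ be a 2-Lipschitz map that collapses the disks of radius $2\eta$ around $y$ and $y'$ to their centers, and is the identity outside the disks of radius $4\eta$.
Define $\pi_m$ by lifting $\pi_0$ to all lifts of the larger disks under $h^m$, and as the identity elsewhere.
By the Koebe theorem, $\pi_m$ is 3-Lipschitz.

Since $y_1$ is not periodic, an orbit needs at least $q$ steps to return to the $5\eta$-neighborhood of $\{y,y'\}$, where $q\to\infty$ as $\eta\to 0$.
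Follow a point under $\Theta_n=\pi_0\circ\dots\circ\pi_{n-1}$.
The indices $m$ at which it lies in the support of $\pi_m$ differ by at least $q$.
So $\Theta_n$ has Lipschitz constant at most $3^{1+n/q}$.

By expansion, the maps $\pi_m$ with $m\ge n$ together move a point of a tile $\tau$ of level $n$ by $O(\eta\diam\tau)$.
Hence, for large $q$, the maps $\Theta_n$ converge uniformly to a map $\Theta$, and
$$
\diam\Theta(\tau)\le C3^{n/q}\diam\tau.
$$
By (\ref{e_area}), we get $e_n(\psi)\le C(9^{1/q}\theta)^n$, which decays for large $q$.

A point in a lift of $D(y,\eta)$ under $h^m$ is first moved only by maps $\pi_{m'}$ with $m'\ge m+q$.
For large $q$, it stays in the corresponding lift of $D(y,2\eta)$, which is then collapsed by $\pi_m$.
The same holds for $y'$.
\end{proof}

\subsection{Removing the jumps}
Let $O'\Subset O$ and $P_i$, $\ell_i$, $d_i$ be given by Proposition \ref{p_nest} for $x=c$.
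Denote the pair of sets in Theorem \ref{t_test} by $O'_*\Subset O_*$.
By Lemma \ref{l_flat}, for small $\eta$ there is a flattened function $\psi$ that equals $1$ on the preimage of a neighborhood of $\overline{O'}$, and $0$ on the preimage of a neighborhood of $X-O$.
Let $\psi_*$ be a similar function for $O'_*\Subset O_*$, with the same $\eta$.

Choose a very small nice set $V$.
Then $\wt V=V^+\sqcup V^-$, where $V^+\subset D(y,\eta)$ and $V^-\subset D(y',\eta)$.
Every leaf in $\wt V$ other than $\{y,y'\}$ bounds a short lift of $A$ and lies in one of the two halves.
Hence every lift of $V^+$ or $V^-$ by an inverse branch of an iterate of $h$ has a connected image in $X$.

Let $U$ range over the components of $\bigcup_{m\ge 0}g^{-m}(V)$.
Each is a pullback of $V$ of degree 1, of some order $m_U$.
Accordingly, $\wt U=U^+\sqcup U^-$.
There is one {\em central} leaf in $\wt U$, of generation $m_U$, with one end in each half.
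Every other leaf lies in one half of some $\wt U$.
If $s$ is close to $t$, then the ends of every $s$-leaf lie in the same halves as the ends of the corresponding leaf.

The function $\psi$ is constant on each half.
Set $\Delta_U=\psi(U^+)-\psi(U^-)$.
By (\ref{e_arc}) and Lemma \ref{l_flat}, there is $\kappa_0>1$ such that
\begin{equation}
\label{e_mass}
M=\sum_U\Delta_U^2\,\kappa_0^{m_U}<\infty.
\end{equation}
Since all $U$ are tiny, $\Delta_U=0$ unless $U$ lies in a fixed compact subset of $O-\overline{O'}$.

For a continuous function $\chi$ with compact support in $\wt V$, let $\chi_U$ be equal to $\chi\circ h^{m_U}$ on $U^+$ and to zero elsewhere.
Set
$$
S\chi=\psi-\sum_U\Delta_U\chi_U.
$$
This function is continuous, equals $1$ on $\wt O'$, and is supported in a fixed compact subset of $\wt O$.
Suppose that $\chi=1$ on the $s$-leaf of generation $0$.
Then $S\chi$ is matched on all central $s$-leaves.
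If $\chi$ is also matched on the $s$-leaves of generations $1,\dots,n$, then $S\chi$ is matched on all $s$-leaves of generations $\le n$.

So one test function $\chi$ at the point $c$ produces all the others.
We will obtain $\chi$ from $S\chi$ itself, by averaging its pullbacks over the nest.

\subsection{A fixed point argument}
Discard the first terms of the nest so that $P_1\Subset V$.
Choose $p$ such that
$$
\Lambda=\sum_{i=1}^p\frac 1{d_i}\ge 32M+2,
$$
and set $a_i=1/(\Lambda d_i)$.
Then $\sum a_i=1$ and $\sum a_i^2d_i=1/\Lambda$.
Define
$$
T\chi=\sum_{i=1}^p a_i\,{\bf 1}_{\wt P_i}\cdot(S\chi)\circ h^{\ell_i}.
$$
The function $T\chi$ is continuous, is supported in $\wt P_1$, and equals $1$ on $\wt P_{p+1}$.

Only now choose $\kappa\in(1,\kappa_0]$, so close to $1$ that $\kappa^{\ell_p}\le 2$ and that the seminorm
$$
\|\xi\|^2=\sum_{n\ge 0}\kappa^ne_n(\xi)
$$
is finite for $\psi$, for $\psi_*$ and for all Lipschitz functions.

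\begin{lemma}
\label{l_sum}
Let $\xi$ be a continuous function on $J$ supported in $V^+$.
Let $\xi_\nu$ be its lifts by inverse branches of $h^{m_\nu}$, extended by zero.
Suppose that at most one $\xi_\nu$ is nonzero at any point.
Then
$$
\Big\|\sum c_\nu\xi_\nu\Big\|^2\le 4\Big(\sum c_\nu^2\kappa^{m_\nu}\Big)\big(\|\xi\|^2+C_\kappa\sup|\xi|^2\big),
$$
where $C_\kappa$ depends only on $\kappa$ and on the tiles.
\end{lemma}

\begin{proof}
If two or more summands are not identically zero on a tile, then each of them vanishes somewhere on it.
So the oscillation of the sum on a tile is always at most twice the largest oscillation of a summand.
Hence $e_n(\sum c_\nu\xi_\nu)\le 4\sum c_\nu^2e_n(\xi_\nu)$.
For $n\ge m_\nu$, we have $e_n(\xi_\nu)\le e_{n-m_\nu}(\xi)$.
For $n<m_\nu$, the support of $\xi_\nu$ meets a bounded number of tiles of level $n$, so $e_n(\xi_\nu)\le C\sup|\xi|^2$.
Now sum over $n$.
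\end{proof}

\begin{proof}[Proof of Theorem \ref{t_test}]
Consider two functions $\chi$, $\chi'$, and let $\xi$ be the restriction of $\chi-\chi'$ to $V^+$.
The difference $T\chi'-T\chi$ is a sum of lifts of $\xi$.
For every $i$ and every $U$ with $\Delta_U\ne 0$, it contains $d_i$ lifts of order $\ell_i+m_U$, with coefficient $a_i\Delta_U$.
They are supported in $\wt P_i-\wt P_{i+1}$, so all lifts have disjoint supports.
By (\ref{e_mass}),
$$
\sum c_\nu^2\kappa^{m_\nu}\le 2M\sum a_i^2d_i\le\frac 1{16},\qquad |c_\nu|\le\frac 12.
$$
Therefore,
$$
\sup|T\chi-T\chi'|\le\tfrac 12\sup|\chi-\chi'|,
$$
$$
\|T\chi-T\chi'\|^2\le\tfrac 14\big(\|\chi-\chi'\|^2+C_\kappa\sup|\chi-\chi'|^2\big).
$$

Start with a Lipschitz function $\chi_0$ that is supported in $\wt V$ and equals $1$ on $\wt P_1$.
Set $\chi_n=T^n\chi_0$.
We have $\|\chi_1\|<\infty$ by Lemma \ref{l_sum}.
The two inequalities show that $\chi_n$ converges uniformly to a continuous function $\chi$ with $\|\chi\|<\infty$.

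We claim that $\chi_n$ is matched on the $s$-leaves of generations $\le n$, for all non-periodic $s$ in a neighborhood of $t$ that does not depend on $n$.
The supports of the summands of $T\chi_n$ lie in fixed compact subsets of the sets $\wt P_i$.
So we can choose the neighborhood such that every $s$-leaf meeting one of these compact sets lies in the corresponding $\wt P_i$, and such that the $s$-leaf of generation $0$ lies in $\wt P_{p+1}$.
The claim then holds for $n=0$.
If it holds for $\chi_n$, then it holds for $S\chi_n$.
Since $\ell_i\ge 1$, the map $h^{\ell_i}$ takes an $s$-leaf of generation $\le n+1$ to a point or to an $s$-leaf of generation $\le n$.
So the claim holds for $\chi_{n+1}$.

Thus $\chi$ is a test function equal to $1$ near $y$ and $y'$.
Define $S_*\chi$ in the same way as $S\chi$, with $\psi_*$ in place of $\psi$.
It is matched on all $s$-leaves for $s$ near $t$.
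By (\ref{e_arc}) and Lemma \ref{l_sum}, we have $\|S_*\chi\|<\infty$.
It equals $1$ on $\wt O'_*$ and has compact support in $\wt O_*$.
Truncating its values to $[0,1]$ preserves all these properties.
\end{proof}

\end{document}
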